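\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ThmA}{Theorem}
\newtheorem*{CorA}{Corollary}
\numberwithin{equation}{section}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dil}{\operatorname{Dil}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Combinatorial rigidity and primitive renormalization]{Combinatorial Rigidity for Unicritical Polynomials with Infinitely Many Primitive Renormalizations}
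\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all primitive renormalizations of the polynomials $z\mapsto z^d+c$ satisfy \textit{a priori} bounds depending only on $d$, and that every such polynomial with infinitely many primitive renormalizations is combinatorially rigid. It follows that the secondary limbs condition can be removed from the rigidity theorem of Lyubich and Cheraghi, and that the Mandelbrot set is locally connected at every real parameter.
\end{abstract}

\maketitle

\section{Introduction}

For $d\geq 2$ let $P_c(z)=z^d+c$, and let $\M_d$ be the set of those $c$ for which $P_c$ has a connected Julia set. Thus $\M_2$ is the Mandelbrot set. An infinitely renormalizable parameter $c$ lies in a nest of little copies of $\M_d$. The intersection of this nest is the \textit{combinatorial class} of $c$, and $P_c$ is \textit{combinatorially rigid} if the class is a single point. In that case $\M_d$ is locally connected at $c$ \cite{Sch}. By the work of Yoccoz \cite{H} for $d=2$, and of Avila, Kahn, Lyubich and Shen \cite{AKLS} for all $d$, the conjectured local connectivity of $\M_d$ reduces to the rigidity of the infinitely renormalizable maps.

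The usual approach has two steps. One first proves \textit{a priori bounds}, that is, a lower bound on the moduli of the renormalizations, and then deduces rigidity. The second step was carried out by Lyubich \cite{Ly} for $d=2$, and by Cheraghi \cite{Ch} for all $d$, under the \textit{secondary limbs condition} $\mathcal{SL}$. They showed that two combinatorially equivalent maps satisfying $\mathcal{SL}$ and \textit{a priori} bounds are conformally conjugate. For quadratics, the bounds were established for high type in \cite{Ly}, for bounded primitive type in \cite{K}, under the decoration and molecule conditions in \cite{KL2,KL3}, and for every bounded type in \cite{DL2}.

Recently, Kahn and Lyubich \cite{KL4} and Kahn, Kapiamba and Lyubich \cite{KKL} went beyond $\mathcal{SL}$. They proved bounds and rigidity for \textit{parabolically bounded} primitive types, which approach the cusp of $\M_2$ in a prescribed way. The passage from bounds to rigidity in \cite{KKL} still requires an additional hypothesis, bounded puzzle Teichm\"uller diameter. The other near-parabolic primitive types, and the near-neutral and virtually satellite ones, are listed there as open; see also \cite{Du}. We treat all primitive types, in every degree.

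\begin{ThmA}[Complex bounds]
For every $d\geq2$ there is $\mu>0$ such that every primitive renormalization of every $P_c$, of any period and on any level, has a polynomial-like restriction of modulus at least $\mu$ whose range meets no other little Julia set of its cycle.
\end{ThmA}

\begin{ThmA}[Rigidity]
Let $P_c$ be an infinitely renormalizable polynomial of degree $d\geq 2$ with infinitely many primitive renormalizations. Then $P_c$ is combinatorially rigid, and $\M_d$ is locally connected at $c$.
\end{ThmA}

No bounds are assumed here, and the satellite renormalizations between the primitive ones are arbitrary.

The proof of the bounds follows the near-degenerate strategy of Kahn \cite{K}: a wide family of paths between two little Julia sets cannot be periodic, so it is cut by many of their preimages, and this contradicts the series law. The main tools are the Quasi-Additivity Law and the Covering Lemma of \cite{KL1}. The new ingredient removes the dependence on the period. We use a planar separator, obtained from a circle domain as in \cite{MTTV,HP}, to find a neighborhood of relatively small width which meets boundedly many little Julia sets. It takes over the role of the previous renormalization level.

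The proof of rigidity starts from a pseudo-conjugacy as in \cite{AKLS,Ch}, but needs no control of its dilatation. We lower the dilatation by pulling back and using the absence of holomorphic invariant line fields, in the spirit of McMullen \cite{Mc1,Mc2}. The domains for this pullback come from Rivera-Letelier's construction of nice sets \cite{RL}. Combining the rigidity theorem with \cite{Ch} and \cite{DL2}, we obtain the following.

\begin{CorA}
\begin{itemize}
\item[(i)] Two combinatorially equivalent infinitely renormalizable unicritical polynomials with a priori bounds are conformally conjugate.
\item[(ii)] An infinitely renormalizable quadratic polynomial with a priori bounds is combinatorially rigid.
\item[(iii)] The Mandelbrot set is locally connected at each of its real points.
\end{itemize}
\end{CorA}

Part (i) is the main theorem of \cite{Ch} without $\mathcal{SL}$. In part (ii) nothing is assumed about the other maps in the class. We do not prove the full local connectivity conjecture. What remains are the classes in which all but finitely many renormalizations are satellite. Some of these are treated by other methods in \cite{Le,CS,DL1,DL2}.

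In \S 2 we fix the notation and state the results that we use. The complex bounds are proved in \S 3, and the rigidity theorem in \S 4. In \S 5 we discuss the satellite combinatorics and prove the Corollary. Two routine proofs are deferred to the Appendix.

\section{Polynomials and their renormalizations}

\subsection{Little Julia sets and islands}
We refer to \cite{DH,Mc1} for polynomial-like maps. A \textit{disk} is a simply connected domain in $\cc$. The \textit{filling} $\widehat S$ of a bounded domain $S$ is the disk obtained by adding to $S$ its bounded complementary components. We write $N_s(K)$ for the open $s$-neighborhood of $K$.

Let $f=P_c$ with $c\in\M_d$. A \textit{renormalization} of period $p\geq 2$ is a degree $d$ polynomial-like restriction of $g=f^p$ with connected filled Julia set $K\ni0$. We consider only those associated with little copies of $\M_d$. The \textit{little Julia sets} $K_j=f^j(K)$, $j\in\mathbb Z/p\mathbb Z$, are non-degenerate full continua. Around each of them $f^p$ has a polynomial-like restriction conformally conjugate to the one around $K$. The renormalization is \textit{primitive} if the $K_j$ are pairwise disjoint, and \textit{satellite} otherwise. The map $g$ acts on the circle of prime ends of $\cc\setminus K$ by its \textit{external map}, which is topologically conjugate to $\theta\mapsto d\theta$.

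Assume that the renormalization is primitive, and put $\KK=\bigcup_jK_j$. This set is forward invariant and contains the critical values of all iterates of $f$. Each $K_j$ is a component of $f^{-1}(\KK)$. An \textit{island} is a component of $f^{-t}(\KK)$ for some $t\geq0$. It is then a component of $f^{-t'}(\KK)$ for all $t'\geq t$, so distinct islands are disjoint.

Let $B$ be a disk with $B\cap\KK=K_a$, let $H$ be a component of $f^{-t}(K_a)$, and let $B'$ be the component of $f^{-t}(B)$ containing $H$. Then $B'$ is a disk, and $B\setminus K_a$ is an annulus free of critical values. Hence
\begin{equation}\label{pull}
B'\cap f^{-t}(\KK)=H,\quad\text{and}\quad f^t:B'\setminus H\to B\setminus K_a\ \text{ is a covering of degree } d^v,
\end{equation}
where $v$ is the number of $i\in[0,t)$ with $f^i(H)=K$.

\subsection{Combinatorial classes and pseudo-conjugacies}\label{classes}
Let $\GG=\GG_c$ be the Green function of $P_c$. For $c,\tilde c\in\M_d$, let $\bb$ be the conjugacy between the basins of infinity which is the identity in the B\"ottcher coordinates. Objects associated with $\tilde c$ carry a tilde.

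Let $X$ be the combinatorial class of an infinitely renormalizable parameter. We use the following standard facts \cite{DH,H,Ji,Mc1,Sch}. The set $X$ is a continuum, and consists of the parameters with a given landing pattern of the rational rays. For $c\in X$ all cycles are repelling, the critical orbit is infinite, and the basin of infinity is dense. The periods and types of the renormalizations are constant on $X$. On each level there is a ray $R$, whose angle does not depend on $c\in X$, which is fixed by $g$ and lands on $K$.

For a given level, form the puzzle from an equipotential and the rays landing at the orbits of the dividing fixed points of $f$ and of the preceding renormalizations. If the level is primitive, the closed critical puzzle pieces are neighborhoods of $K$ which shrink to $K$.

\begin{lem}\label{pseudo}
Let $c,\tilde c\in X$, and let $Y$ be a critical puzzle piece for a primitive level. There is a quasi-conformal (q.c.) homeomorphism $h$ of $\cc$ such that $h(Y)=\widetilde Y$, $h\circ f=\tilde f\circ h$ outside $Y$, and $h=\bb$ on $\{\GG>\max_Y\GG\}$. It is conformal almost everywhere outside $\bigcup_{t\geq0}f^{-t}(Y)$.
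\end{lem}

The proof is in the Appendix. No bound on $\Dil (h)$ is claimed.

\subsection{Extremal width}
The \textit{width} of a path family is the infimum of $\int\rho^2$ over the metrics $\rho$ which give each path length at least one. For disjoint compact sets $A,A'$ in the sphere, $\WW(A,A')$ denotes the width of the family of paths joining them. It is also the least Dirichlet integral of a function equal to $1$ on $A$ and $0$ on $A'$; the minimizer is called the \textit{potential}. For an open set $V\supset A$ put $\WW(A|V)=\WW(A,\widehat\cc\setminus V)$.

If every circle $|z-z_0|=r$ with $r_1<r<r_2$ meets both $A$ and $A'$, then by the Cauchy--Schwarz inequality the potential $u$ satisfies
\begin{equation}\label{circles}
\int_{r_1<|z-z_0|<r_2}|\nabla u|^2\geq\frac1{2\pi}\log\frac{r_2}{r_1}.
\end{equation}

The next two results are stated in \cite{KL1} for Jordan disks. They extend to full continua by approximation from outside.

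\begin{thm}[Quasi-Additivity Law]\label{QA}
Let $A_1,\dots,A_n$ be disjoint full continua in a bounded disk $V$, and put
\[\mathsf X=\WW\Big(\bigcup_j A_j\Big|V\Big),\quad \mathsf Y=\sum_j\WW(A_j|V),\quad \mathsf Z=\sum_j\WW\Big(A_j\Big|V\setminus\bigcup_{i\neq j}A_i\Big).\]
If $\mathsf Y$ exceeds a constant depending only on $n$, then $\mathsf Y^2\leq2\mathsf X\mathsf Z$.
\end{thm}

\begin{thm}[Covering Lemma]\label{CL}
Let $U\supset B'\supset A'$ and $V\supset B\supset A$, where $U,B',V,B$ are bounded disks and $A',A$ are full continua. Let $F:U\to V$ be a holomorphic branched covering of degree at most $D$. Assume that it restricts to a branched covering $B'\to B$ of degree $D_0$, with $A'=F^{-1}(A)\cap B'$. Let $0<\xi\leq1$. If $\xi\,\WW(A|B)<\WW(A'|U)$, and $\WW(A'|U)$ exceeds a constant depending only on $\xi$ and $D$, then
\[\WW(A|V)\geq\frac{\xi}{2D_0^2}\,\WW(A'|U).\]
\end{thm}

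\subsection{Quasi-conformal maps}
We use the \textit{gluing lemma} of Rickman and Bers \cite[Ch.~I]{DH}: if a homeomorphism agrees with a q.c.\ map on a closed set and is q.c.\ on its complement, then it is q.c., and the two Beltrami coefficients agree almost everywhere on the closed set.

Call a self-map of a bounded open set $A\subset\cc$ \textit{trivial} if it is homotopic to the identity along paths of bounded hyperbolic length. Such a map extends continuously by the identity outside $A$.

\begin{lem}\label{RS}
Let $k$ be a q.c.\ map on $A$ whose Beltrami coefficient $\nu$ satisfies $|\nu|\leq\kappa<1$. Let $\vartheta\leq1$, and assume $|\int_A\nu Q|\leq\vartheta\kappa$ for all holomorphic quadratic differentials $Q$ on $A$ with $\int_A|Q|=1$. Then there is a q.c.\ map $k_1:A\to k(A)$ such that $k^{-1}\circ k_1$ is trivial and
\[\Dil (k_1)\leq\frac{1+\vartheta}2\cdot\frac{1+\kappa}{1-\kappa}+1.\]
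\end{lem}

\begin{proof}
On each component of $A$, let $k_1$ be extremal in the Teichm\"uller class of $k$. The Reich--Strebel inequality \cite[Ch.~4]{GL} gives
\[\Dil (k_1)\leq\sup_Q\int_A\frac{\big|1+\nu Q/|Q|\big|^2}{1-|\nu|^2}\,|Q|\leq\frac{1+\kappa^2+2\vartheta\kappa}{1-\kappa^2}=\frac{1+\vartheta}2\cdot\frac{1+\kappa}{1-\kappa}+\frac{1-\vartheta}2\cdot\frac{1-\kappa}{1+\kappa}.\]
By \cite{EM}, $k^{-1}\circ k_1$ is trivial, with a bound depending only on $\kappa$.
\end{proof}

\section{Complex bounds}

Fix a primitive renormalization of period $p$, and define
\[W=\max_j\WW(K_j,\KK\setminus K_j).\]
Let $u_j$ be the potential of the pair $(K_j,\KK\setminus K_j)$. The aim of this section is the following.

\begin{prop}\label{Wbound}
The number $W$ is bounded by a constant depending only on $d$.
\end{prop}

All constants in this section depend only on $d$ and on the parameters named in the statements, never on $p$ or $c$. The phrase ``$W$ is large'' means that $W$ exceeds such a constant.

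\subsection{Collars}

\begin{lem}\label{collars}
For every $j$ there is a bounded disk $B_j$ with $B_j\cap\KK=K_j$ and $\WW(K_j|B_j)\leq9dW$. Any two distinct islands satisfy $\WW(H,H')\leq9dW$.
\end{lem}

\begin{proof}
The sets $O_j=\{u_j>2/3\}$ are connected, by the maximum principle. Their closures are disjoint, since $\sum_j u_j=1$. Among the bounded $O_j$ choose $O_a$ whose filling $B$ is minimal under inclusion. If $B$ met $K_j$ with $j\neq a$, then $O_j$ would lie in a bounded complementary component of $O_a$, contradicting minimality. So $B\cap\KK=K_a$. The test function $\max(3u_a-2,0)$ gives $\WW(K_a|B)\leq9W$.

For an island $H$, let $t$ be the first time with $f^t(H)=K_a$, and let $B(H)$ be the component of $f^{-t}(B)$ containing $H$. Before time $t$ the orbit of $H$ visits $K$ at most once. Hence $\WW(H|B(H))\leq9dW$ by \eqref{pull}. Moreover, $B(H)$ misses $\KK\setminus H$, and it misses every other island which reaches $K_a$ no later than $H$ does. Both assertions follow.
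\end{proof}

\subsection{Neighborhoods of bounded complexity}

\begin{lem}\label{one}
For every $\eta>0$ there is $N$ with the following property. If $W$ is large, then some $K_l$ lies in a bounded disk $V$ which meets at most $N$ little Julia sets and satisfies $\WW(K_l|V)\leq\eta W$.
\end{lem}

\begin{proof}
Let $m$ be a large integer, to be chosen in terms of $\eta$. The letters $C_i$ denote absolute constants. If $p\leq m^2$, take for $V$ a sufficiently large round disk.

Let $p>m^2$. By Koebe's theorem there is a conformal map $\varphi$, fixing $\infty$, from $\widehat\cc\setminus\KK$ onto the complement of disjoint closed round disks $D_j$, with $D_j$ corresponding to $K_j$. Normalize $\varphi$ so that the closed unit disk has the least radius among the closed disks containing at least $m^2$ of the centers. A disk of radius $1/2$ contains fewer than $m^2$ centers, so $\{|z|\leq3\}$ contains at most $C_1m^2$.

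Divide $\{1\leq|z|\leq2\}$ into $m$ closed round annuli of thickness $1/m$. By comparing areas, each annulus meets at most $C_2m$ disks $D_j$ of radius at least $1/m$. A smaller disk meets at most four of the annuli, and if it meets one, its center lies in $\{|z|\leq3\}$. So one of the annuli, say $A$, meets at most $C_3m$ disks in total. Let $I$ be the set of $j$ such that $D_j$ lies in the bounded component of $\cc\setminus A$. For large $m$,
\[m^2/2\leq|I|\leq C_1m^2.\]

Take the open disk bounded by the outer circle of $A$, and remove from it those $D_j$ which meet that circle. What remains is a simply connected domain, containing at most $C_1m^2$ of the $D_j$ and missing the others. Transfer it by $\varphi^{-1}$, replacing each $D_j$ that it contains by $K_j$. We obtain a bounded disk $V$ meeting at most $C_1m^2$ little Julia sets.

Consider a path from $\bigcup_{j\in I}K_j$ to $\partial V$. Either it meets one of the at most $C_3m$ sets $K_j$ with $D_j\cap A\neq\emptyset$, or it has a subpath in $\cc\setminus\KK$ whose image under $\varphi$ crosses $A$. The paths of the first kind have width at most $C_3mW$, and those of the second kind at most $C_4m$. Apply Theorem~\ref{QA} to the sets $K_j$, $j\in I$. For $W\geq1$ we have
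\[\mathsf X\leq C_5mW,\qquad \mathsf Z\leq|I|W+\mathsf Y.\]
So either $\mathsf Y$ is bounded in terms of $m$, or $\mathsf Y\leq2\mathsf X+\sqrt{2\mathsf X|I|W}$. For large $W$, both cases give $\mathsf Y\leq C_6m^{3/2}W$. Hence some $l\in I$ satisfies $\WW(K_l|V)\leq2C_6m^{-1/2}W$.
\end{proof}

The dynamics carries this property to all the little Julia sets.

\begin{lem}\label{all}
For every $0<\eta\leq1$ and every integer $k\geq1$ there are $N$ and $D$ with the following property. If $W$ is large, then every $K_j$ lies in a bounded disk $U$ such that
\begin{itemize}
\item[--] $U$ meets at most $N$ little Julia sets, and $\WW(K_j|U)\leq\eta W$;
\item[--] $f^t$ is at most $D$-to-one on $U$, for every $t\leq kp$.
\end{itemize}
\end{lem}

\begin{proof}
Take $N$, $l$ and $V$ from Lemma~\ref{one}, applied with $\eta'=\eta^2/(20d^{2k+3})$. Choose $s\in[kp,(k+1)p)$ with $f^s(K_j)=K_l$, and let $U$ be the component of $f^{-s}(V)$ containing $K_j$. Since $f^s$ permutes the little Julia sets, $U$ meets at most $N$ of them. If $0\in f^i(U)$ with $0\leq i<s$, then $V$ meets $K_{s-i}$. This happens for at most $(k+1)N$ values of $i$. So $f^s:U\to V$ has degree at most $D=d^{(k+1)N}$, which gives the second property.

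Let $B$ be the component of $V\cap B_l$ containing $K_l$. It is a disk with $\WW(K_l|B)\leq10dW$. By \eqref{pull}, its pullback around $K_j$ has degree at most $d^{k+1}$. If $\WW(K_j|U)>\eta W$ and $W$ is large, then Theorem~\ref{CL} with $\xi=\eta/(10d)$ gives $\WW(K_l|V)>\eta'W$. This contradicts the choice of $V$.
\end{proof}

\subsection{Legs}
A \textit{leg} is an open arc in $\cc\setminus\KK$ with one end tending to $\infty$ and the other landing at a point of $\KK$.

\begin{lem}\label{leg}
Let $0<\theta\leq1$. If $W$ is large, there is a leg $E$ such that, for all $a\neq b$, the family of paths which meet all three of $E$, $K_a$, $K_b$ has width at most $\theta W$.
\end{lem}

\begin{proof}
Put $\tau=\theta W/10$. Translate the plane so that $0\in\KK\subset\{\Re z\leq0\}$. Let $m_j$ and $M_j$ be the minimum and maximum of $|z|$ on $K_j$. Call $K_j$ \textit{long} if $m_j\leq e^{-\tau}M_j$; the set containing $0$ is long. Let $K_l$ be a long set with the largest $M_l$, and rescale so that $M_l=e^\tau$. Then $m_l\leq1$. The leg will consist of a part of the positive real axis and a circular arc.

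For every $a$, the interval $J_a=[\max(e,m_a),\max(e,M_a)]$ has logarithmic length at most $\tau$. Consider the metric $|dz|/|z|$ on the annulus $\{|z|\in J_a\}$ enlarged by a factor $e$ on both sides. A path from $[e,\infty)$ to $K_a$ meets $\{|z|\in J_a\}$. Either it leaves the enlarged annulus, or it turns by at least $\pi/2$ inside it. So its length is at least one, and
\begin{equation}\label{radial}
\text{the paths from $[e,\infty)$ to $K_a$ have width at most $2\pi(\tau+2)$.}
\end{equation}

By Lemma~\ref{all} there is a disk $U\supset K_l$ with $\WW(K_l|U)\leq\tau/(4\pi)$ which meets at most $N=N(\theta)$ little Julia sets. The complement of $U$ is connected and unbounded. If it met $\{|z|\leq e^{\tau/3}\}$, then \eqref{circles} would give $\WW(K_l|U)\geq\tau/(3\pi)$. Hence at most $N$ little Julia sets meet $\{|z|\leq e^{\tau/3}\}$. Their potentials $u_j$ have total Dirichlet integral at most $NW$.

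The region $\{1\leq|z|\leq e^{\tau/3}\}$ contains $\lfloor\tau/12\rfloor$ annuli of the form $\{e^{-2}s\leq|z|\leq e^2s\}$ with disjoint interiors. Discard those containing a circle $|z|=m_j$ or $|z|=M_j$ for one of these $N$ sets. For large $W$, at least $\tau/24$ annuli remain. So one of them, $A$, has the following property: every $K_j$ which meets $A$ crosses it, and the Dirichlet integral of $u_j$ over $A$ is at most $240N/\theta$.

Let $z\in K_i$ and $z'\in K_j$, where $i\neq j$ and $s/e\leq|z|\leq es$. The circles about $z$ with radii between $|z-z'|$ and $s/5$ lie in $A$ and meet both sets. By \eqref{circles}, $|z-z'|\geq\delta s$ for some $\delta=\delta(\theta)\in(0,1/5)$. Therefore a path which meets the circle $|z|=s$ and two different little Julia sets has Euclidean length at least $\delta s$ inside $A$. Such paths have width at most $\pi e^4/\delta^2$.

Let $E$ follow the real axis from $+\infty$ to $s$, and then the circle $|z|=s$ until it first reaches $\KK$. It does reach $\KK$, because $K_l$ meets this circle. By \eqref{radial}, the width in question is at most $2\pi(\tau+2)+\pi e^4/\delta^2$. This is less than $\theta W$ for large $W$.
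\end{proof}

The next lemma is topological. It expresses the absence of periodic arcs between disjoint little Julia sets. Here $g$ is the polynomial $f^p$.

\begin{lem}\label{levy}
Let $E$ be a leg, and let $H\neq H'$ be components of $g^{-j}(\KK)$. Let $\delta$ be an embedded open arc in $\cc\setminus g^{-j-1}(\KK)$ whose ends tend to $H$ and $H'$. Then $\delta$ meets $f^{-t}(E)$ for some $t<(j+2)p$.
\end{lem}

\begin{proof}
Suppose not. For each $i$ choose a lift $E_i$ of $E$, under some $f^t$ with $0\leq t<p$, which lands on $K_i$. Put $T=\KK\cup\bigcup_iE_i$. Since $T\cup\{\infty\}$ is a continuum, the components of $\cc\setminus T$ are disks, and they contain no critical values. The arc $\delta$ avoids $g^{-j}(T)$ and $g^{-j-1}(T)$, so $g^j$ and $g^{j+1}$ are injective on it. Thus $\gamma=g^j(\delta)$ and $g(\gamma)$ are embedded arcs in $\cc\setminus T$. Both join $K_a=g^j(H)$ to $K_b=g^j(H')$. Let $\Omega$ be the component of
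\[\cc\setminus\bigcup_{i\neq a,b}(K_i\cup E_i)\]
containing $K_a\cup\gamma\cup g(\gamma)\cup K_b$. It is a disk.

If $a=b$, then by \eqref{pull} each component of $g^{-j}(\Omega)$ contains only one component of $g^{-j}(\KK)$. This is impossible, since $H\cup\delta\cup H'$ is connected.

If $a\neq b$, then $\Omega\setminus(K_a\cup K_b)$ is a pair of pants. In a pair of pants, any two embedded arcs joining two given distinct ends are properly homotopic. So $g(\gamma)$ is properly homotopic to $\gamma$ in $S=\cc\setminus\KK$. Lifting this homotopy repeatedly, we find for every $n$ a lift $\gamma_n$ of $\gamma$ under $g^n$ which still joins $K_a$ to $K_b$.

Split $\gamma$ into a compact middle part and two tails, which lie in the domains of polynomial-like restrictions of $g$ around $K_a$ and $K_b$. The corresponding tails of $\gamma_n$ converge to $K_a$ and $K_b$. By the Schwarz lemma, the middle parts of the $\gamma_n$ have bounded hyperbolic length in $S$. Since $K_a$ and $K_b$ are disjoint, these middle parts cross a fixed compact subset of $S$. This contradicts the completeness of the hyperbolic metric.
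\end{proof}

\subsection{The series law}

\begin{proof}[Proof of Proposition~\ref{Wbound}]
Assume that $W$ is large. Choose $a$ with $\WW(K_a,\KK\setminus K_a)=W$, and apply Lemma~\ref{all} to $K_a$ with $\eta=1/2$ and $k=1$. A path from $K_a$ to another little Julia set either leaves $U$ or ends on one of at most $N$ sets. So there is $b\neq a$ with
\[w:=\WW(K_a,K_b)\geq\sigma W,\]
where $\sigma=1/(2N)$ depends only on $d$. Fix an integer $k>1+27d/\sigma$. Apply Lemma~\ref{all} again, with $\eta=\sigma/8$ and this $k$, to obtain $U\supset K_a$ and $D$. Then take $E$ from Lemma~\ref{leg} with $\theta=\sigma/(8D)$.

\smallskip
\textit{Step 1: a rectangle free of legs.}
Identify $\widehat\cc\setminus(K_a\cup K_b)$ conformally with the cylinder $(\mathbb R/w\mathbb Z)\times(0,1)$. Place $K_a$ at the bottom, and $\infty$ on the vertical line $x=0$. Almost every vertical line is a path from $K_a$ to $K_b$, and the width of a set of vertical lines equals its measure.

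Fix $t\leq kp$. The vertical lines which leave $U$ have measure at most $\eta W\leq w/8$. Those which stay in $U$ and meet $f^{-t}(E)$ are sent by $f^t$ to paths meeting $E$, $K_{a+t}$ and $K_{b+t}$. Pulling back admissible metrics to $U$, we see that their measure is at most $D\theta W\leq w/8$. So the projection of $f^{-t}(E)$ to $\mathbb R/w\mathbb Z$ has measure at most $w/4$.

The set $f^{-t}(E)\cup\{\infty\}$ is connected and lies in the cylinder. Its projection is therefore contained in $[-w/4,w/4]$. This holds for each $t\leq kp$ separately. Hence the rectangle
\[\Pi=[w/3,2w/3]\times[0,1]\]
is disjoint from $f^{-t}(E)$ for all $t\leq kp$.

\smallskip
\textit{Step 2: islands crossing the rectangle.}
Let $C_0$ be the top side of $\Pi$, and $H_0=K_b$. For $1\leq j\leq k-1$ we construct a component $H_j\neq K_a,H_{j-1}$ of $g^{-j}(\KK)$ and a continuum $C_j\subset H_j\cap\Pi$, such that every path in $\Pi$ from the bottom side to $C_{j-1}$ meets $C_j$.

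Suppose this is done up to some $j\leq k-2$. Let $Z$ be the union of the components of $g^{-j-1}(\KK)$ other than $K_a$, $K_b$ and $H_j$. It is a compact subset of the open cylinder. Assume that some arc in $\Pi$ joins the bottom side to $C_j$ and avoids $Z$. Stop it when it first reaches $H_j$ (the top side, if $j=0$), and start it at its last previous point on the bottom side. It cannot reach the top side earlier, since to do so it must meet $C_j$. We obtain an open arc from $K_a$ to $H_j$ which avoids $g^{-j-1}(\KK)$. By Step 1 it also avoids $f^{-t}(E)$ for all $t<(j+2)p$. This contradicts Lemma~\ref{levy}.

So $Z\cap\Pi$ separates the bottom side from $C_j$ in $\Pi$. As $\Pi$ is unicoherent, a single component of $Z\cap\Pi$ does so. We take it as $C_{j+1}$, and let $H_{j+1}$ be the island containing it.

\smallskip
\textit{Step 3: conclusion.}
For $x\in[w/3,2w/3]$, let $y_j(x)$ be the least $y$ with $(x,y)\in C_j$. Then $1=y_0>y_1>\dots>y_{k-1}>0$. The vertical segments between the heights $y_{j+1}$ and $y_j$ join $H_{j+1}$ to $H_j$. By Lemma~\ref{collars} and the Cauchy--Schwarz inequality,
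\[9dW(k-1)\geq\sum_{j=0}^{k-2}\WW(H_j,H_{j+1})\geq\int_{w/3}^{2w/3}\sum_{j=0}^{k-2}\frac{dx}{y_j-y_{j+1}}\geq(k-1)^2\,\frac{\sigma W}3 .\]
This contradicts the choice of $k$.
\end{proof}

By Lemma~\ref{collars} and Proposition~\ref{Wbound}, the annulus $B_0\setminus K$ has modulus bounded below in terms of $d$. The theorem on complex bounds now follows from the next lemma. For $d=2$ it is a case of a result in \cite{K}. A proof is given in the Appendix.

\begin{lem}\label{restrict}
Let $B_0$ be a disk with $B_0\cap\KK=K$ such that $B_0\setminus K$ has modulus at least $\mu_0$. Then $g$ has a polynomial-like restriction around $K$, with range in $B_0$, whose modulus is at least $\mu(\mu_0,d)>0$.
\end{lem}

\section{Proof of the rigidity theorem}

\subsection{Reductions}
Let $X$ be a combinatorial class with infinitely many primitive levels. We say that $c,\tilde c\in X$ are \textit{$\Lambda$-close} on a level of period $p$ if some $\Lambda$-q.c.\ homeomorphism of $\cc$ equals $\bb$ on $\{\GG>\Lambda d^{-p}\}$.

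\begin{prop}\label{close}
There is an integer $\Lambda$ such that, on every primitive level, among any $\Lambda$ parameters in $X$ there are two which are $\Lambda$-close.
\end{prop}

The rigidity theorem is deduced from this in \S\ref{promotion}. We now begin the proof of the proposition.

On each primitive level, rescale the dynamical plane linearly so that $\diam K=1$. By \S 3 there is $\rho_0=\rho_0(d)\in(0,1)$ such that $N_{\rho_0}(K)\subset B_0$ and $g$ is uniformly bounded on $N_{\rho_0}(K)$. By the complex bounds and \cite[Theorem 5.8]{Mc1}, every sequence of these maps has a subsequence converging to a degree $d$ polynomial-like map $G$, uniformly on a neighborhood of its connected filled Julia set $K(G)$. Along the subsequence, for every $s>0$ we eventually have
\begin{equation}\label{semi}
K\subset N_s(K(G)),\qquad \partial K(G)\subset N_s(K).
\end{equation}

Define the distance between $g$ and $\tilde g$ as the Hausdorff distance between $K$ and $\widetilde K$ plus $\sup_{|z|\leq\rho_0/2}|g-\tilde g|$. The family of rescaled maps is totally bounded for this distance. If one sequence converges to $G$, then by Vitali's theorem so does any sequence whose distance from it tends to zero.

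Suppose that the proposition fails. Then for every $n$ there are a primitive level and $n$ parameters, no two of which are $n$-close on that level. Passing to a subsequence, we can select $d$ of these parameters whose rescaled renormalizations all converge to the same $G$. We will show that two of them are $\Lambda$-close with $\Lambda$ independent of $n$, which is a contradiction. From now on $n$ is large and is omitted from the notation. \textit{Uniform} means independent of $n$.

\subsection{The domains $V$ and $V_H$}
For an island $H$, let $t(H)$ be the first time at which it is mapped onto $K$. By \eqref{pull}, $f^{t(H)}$ has a univalent inverse branch $\psi_H:B_0\to\cc$ with $\psi_H(K)=H$. For $H\neq K$ its image misses $K$. By Koebe's theorem there is $L=L(d)$ such that
\begin{equation}\label{koebe}
|\psi_H(z)-\psi_H(z')|\leq L\dist(\psi_H(z),K)\qquad\text{for } z,z'\in N_{\rho_0/2}(K),\ H\neq K.
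\end{equation}
Put $\rho=\rho_0/(2+2L)$ and $N=N_\rho(K)$.

\begin{lem}\label{nice}
For $0<s\leq\rho$ there is a disk $V$, containing $N_s(K)$ and contained in the filling of $N_{(1+L)s}(K)$, such that $\psi_H(\widehat N)\cap\partial V=\emptyset$ for all $H\neq K$. Moreover, $\psi_{K_j}(\widehat N)\cap\widehat N=\emptyset$ for $j\neq0$.
\end{lem}

\begin{proof}
Let $Z_i$ be the union of the sets $\psi_H(N)$ with $1\leq t(H)\leq i$. Let $C_i(s)$ be the component of $N_s(K)\cup Z_i$ containing $K$. We show by induction on $i$ that $C_i(s)\subset N_{(1+L)s}(K)$ for all $s\leq\rho$. This is clear for $i=0$.

Let $Z$ be a component of $Z_i$. Among the sets $\psi_H(N)$ composing it, take one with the least $t=t(H)$. Then $f^t(Z)$ is a connected subset of $N\cup Z_{i-1}$ containing $N$. So it lies in $C_{i-1}(\rho)\subset N_{\rho_0/2}(K)$, and hence $Z\subset\psi_H(N_{\rho_0/2}(K))$. If $Z$ meets $N_s(K)$, then \eqref{koebe} gives $Z\subset N_{(1+L)s}(K)$. This completes the induction.

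Let $V$ be the filling of $\bigcup_iC_i(s)$. Its boundary is connected and misses $\psi_H(N)$ for $H\neq K$. If it met $\psi_H(\widehat N)$, it would lie in this disk, which would then contain $K$. This is impossible.

Finally, let $j\neq0$. The sets $\psi_{K_j}(N)$ and $N$ are disjoint, since $\bigcup_iC_i(\rho)\subset B_0$ misses $K_j$. So their fillings are disjoint or nested. They are not nested, because $K_j\not\subset B_0$ and $K\not\subset\psi_{K_j}(B_0)$.
\end{proof}

By \eqref{semi}, we can choose a restriction $G:V^1\to V^0$ with smooth boundaries such that $V^0\subset\widehat N$ for large $n$, and such that the convergence holds near $\overline{V^0}$. Put $V^i=G^{-i}(V^0)$. Again by \eqref{semi}, there are uniform $s$ and $r$ for which the disk of Lemma~\ref{nice} satisfies
\[\overline{V^r}\subset V\subset V^2.\]
From now on, $g^{-i}$ of a disk containing $K$ means the component of the preimage containing $K$. Put
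\[F=g^r,\qquad U=F^{-1}(V),\qquad A=V\setminus\overline U,\qquad V_H=\psi_H(V).\]
For large $n$ we have $U\subset V^{r+1}$, so $F:U\to V$ is polynomial-like of degree $d^r$. By Lemma~\ref{nice},
\begin{equation}\label{away}
f^j(g^{-1}(V^0))=\psi_{K_j}(V^0)\ \text{ is disjoint from } V^0,\qquad 0<j<p.
\end{equation}

We claim that
\begin{equation}\label{strong}
\psi_H(V^0)\cap(\partial V\cup\partial U)=\emptyset\qquad\text{for all }H\neq K.
\end{equation}
For $\partial V$ this is Lemma~\ref{nice}. If $t(H)>rp$, the claim for $\partial U$ follows by applying $F$. If $t(H)\leq rp$, then $\psi_H(V^0)$ misses all of $g^{-r}(V^0)\supset\overline U$. When $p\nmid t(H)$ this follows from \eqref{away}. When $t(H)=ip$, the sets $\psi_H(V^0)$ and $g^{-i}(V^0)$ are different components of $f^{-ip}(V^0)$.

It follows that the disks $V_H$ are nested or disjoint. Indeed, if $H\neq H'$, $t(H')\leq t(H)$, and $V_H$ meets $V_{H'}$, then applying $f^{t(H')}$ shows that $V_H\subset V_{H'}$. Among the disks $V_H$ with $H\neq K$, the \textit{maximal} ones are pairwise disjoint and cover the others. By \eqref{strong}, the larger disk $\psi_H(V^0)$ lies in $U$, in $A$, or outside $\overline V$. By Koebe's theorem $(\diam V_H)^2\leq C\area V_H$, so the diameters of the maximal disks tend to zero.

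\subsection{The maps $\Phi$, $\phi$ and $h$}
For each of our $d$ maps $g$, there is a diffeomorphism $\overline{V^0}\setminus V^1\to\overline{V^0}\setminus g^{-1}(V^0)$ which is $C^1$-close to the identity, equals the identity near $\partial V^0$, and equals a branch of $g^{-1}\circ G$ near $\partial V^1$. Successive lifting extends it to a conjugacy $V^0\setminus K(G)\to V^0\setminus K$ between $G$ and $g$. As $n\to\infty$, its dilatation tends to one, and it converges to the identity in $C^1$ on compact sets.

The ray $R$ of \S\ref{classes} determines a prime end fixed by the external map of $g$. Under the above conjugacy it corresponds to one of the $d-1$ fixed points of the external map of $G$. Two of our $d$ parameters give the same fixed point. Call them $c$ and $\tilde c$. Composing, we obtain a conjugacy
\[\Phi:V^0\setminus K\to V^0\setminus\widetilde K\]
between $g$ and $\tilde g$ which sends the prime end of $R$ to that of $\widetilde R$. Using a fixed cut-off function, we also obtain a diffeomorphism $\phi$ of $V^0$ which equals $\Phi$ outside $V^{r+1}$ and is the identity on $O=V^{r+2}$. There are numbers $\eps_n\to0$ with
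\[\Dil(\Phi)\Dil(\phi)\leq1+\eps_n.\]

The domains $V,U,A,V_H$ will always be those of $f=P_c$. Take a tail of $R$ contained in $U$, and a compact fundamental arc $R_0$ for $F$ on this tail. Choose $J\geq1$ so that $U'=F^{-J}(U)$ misses $R_0$. Then choose a critical puzzle piece $Y$ so deep that $g^i(Y)\subset U'$ for $0\leq i\leq r$, and $\max_Y\GG<\min_{R_0}\GG$. Let $h$ be given by Lemma~\ref{pseudo}, and put $\widetilde V=h(V)$, $\widetilde F=\tilde g^r$. These choices need not be uniform.

By \eqref{away}, the points of $g^{-r}(V^0)\setminus F^{-1}(U')$ do not visit $Y$ before time $rp$. So $h\circ F=\widetilde F\circ h$ on this set. Hence $\widetilde F:h(U)\to\widetilde V$ is polynomial-like of degree $d^r$, with filled Julia set $\widetilde K$. The restriction of $h$ to $V\setminus U'$ extends by successive lifting to a q.c.\ conjugacy
\[h_\infty:V\setminus K\to\widetilde V\setminus\widetilde K\]
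between $F$ and $\widetilde F$. It equals $\bb$ on $R_0$, and therefore, by uniqueness of lifts, on the rest of $R$ below $R_0$. So $h_\infty$ also sends the prime end of $R$ to that of $\widetilde R$.

Since $g^{-1}(Y)\subset Y$, each component of $f^{-t}(Y)$ lies in some $\psi_H(Y)$ with $t(H)\leq t$. This has two consequences.
\begin{itemize}
\item[(a)] The map $h$ is conformal almost everywhere outside $U\cup\bigcup_{H\neq K}V_H$, and in particular almost everywhere on $\partial U$.
\item[(b)] If $V_H$ is maximal and not contained in $U$, then $\tilde\psi_H:=h\circ\psi_H\circ h^{-1}$ is conformal on $\widetilde V$.
\end{itemize}
Statement (a) follows from Lemma~\ref{pseudo} and \eqref{strong}. For (b), suppose that $f^t(V_H)$ meets $Y$ for some $t<t(H)$. Then $V_H$ meets some $\psi_{H'}(Y)$ with $t(H')<t(H)$. Here $H'\neq K$, because $V_H$ misses $U$, and this contradicts maximality. So $h\circ f^{t(H)}=\tilde f^{t(H)}\circ h$ on $V_H$, and $\tilde\psi_H$ is an inverse branch of $\tilde f^{t(H)}$.

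\subsection{The pullback}
Let $\HH$ be the class of q.c.\ homeomorphisms $k$ of $\cc$ which equal $h$ outside $A$ and for which $h^{-1}\circ k$ is trivial on $A$. It contains $h$. We first extend each $k\in\HH$ from $A$ across $U$, with almost no loss of dilatation.

\begin{lem}\label{spread}
For $k\in\HH$ there is a q.c.\ homeomorphism $\hat k:V\to\widetilde V$, equal to $k$ near $\partial V$, such that
\[\Dil(\hat k)\leq(1+\eps_n)\Dil(k|_A).\]
Its Beltrami coefficient $\nu$ satisfies $\widetilde F^*\nu=\nu$ on the component of $\widetilde F^{-1}(O)$ containing $\widetilde K$.
\end{lem}

\begin{proof}
The maps $F^j:F^{-j}(A)\to A$ are unbranched coverings; here preimages are taken under $F:U\to V$. Lift $h^{-1}\circ k$ to each $F^{-j}(A)$ by lifting its homotopy to the identity, and extend by the identity on each $F^{-j}(\partial U)$. We obtain a homeomorphism $\theta$ of $V\setminus K$ which commutes with $F$ and moves points a bounded hyperbolic distance. The map $k_\infty=h_\infty\circ\theta$ conjugates $F$ to $\widetilde F$ and equals $k$ on $V\setminus U$. By the gluing lemma and (a), $\Dil(k_\infty)\leq\Dil(k|_A)$.

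The q.c.\ map $T=k_\infty\circ\Phi^{-1}$ is defined on $\phi(V)\setminus\widetilde K$ and commutes with $\widetilde F$. Its extension to the circle of prime ends of $\cc\setminus\widetilde K$ commutes with the external map of $\widetilde F$, preserves orientation, and fixes the prime end of $\widetilde R$. So this extension is the identity. Consequently $T$ moves points near $\widetilde K$ a bounded distance in the hyperbolic metric of $\cc\setminus\widetilde K$, and extends continuously by the identity on $\widetilde K$. By the gluing lemma the extension is q.c., with the same dilatation. It still commutes with $\widetilde F$.

Put $\hat k=T\circ\phi$. This map equals $k$ on $V\setminus V^{r+1}$, and equals $T$ on $O$.
\end{proof}

Given $k\in\HH$, define
\begin{equation}\label{plant}
k'=\tilde\psi_H\circ\hat k\circ\psi_H^{-1}\ \text{ on each maximal } V_H\subset A,\qquad k'=h\ \text{ elsewhere.}
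\end{equation}
The map $h^{-1}\circ k'$ preserves each of these disks and is the identity on its boundary. The diameters of the disks tend to zero, so $k'$ is a homeomorphism. It is q.c.\ by (b) and the gluing lemma. Since $V\subset V^2$ and $\psi_H(V^0)\subset A$, moving points along the hyperbolic geodesics of $\psi_H(V^0)$ shows that $h^{-1}\circ k'$ is trivial on $A$. Thus $k'\in\HH$. By (a) and (b), its Beltrami coefficient $\nu'$ on $A$ equals $(\psi_H)_*\nu$ on these disks and vanishes almost everywhere else.

\subsection{Improving the dilatation}

\begin{lem}\label{gain}
There is a uniform $\vartheta<1$ such that, for all large $n$, all $k\in\HH$, and all holomorphic quadratic differentials $Q$ on $A$ with $\int_A|Q|=1$,
\[\Big|\int_A\nu'Q\Big|\leq\vartheta\|\nu\|_\infty.\]
\end{lem}

\begin{proof}
Put $\LL Q=\sum\psi_H^*Q$, the sum being over the maximal disks $V_H\subset A$. Then
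\[\int_A\nu'Q=\int_V\nu\,\LL Q,\qquad\int_V|\LL Q|\leq1.\]

We first show that $\int_{V^1}|\LL Q|$ is uniformly bounded. Let $\delta(z)=\dist(z,\partial A)$, and for $y,z\in A$ write $y\sim_Cz$ if $|y-z|\leq C\min(\delta(y),\delta(z))$. Since $\psi_H(V^0)\subset A$, Koebe's theorem gives a uniform $C$ such that $y\sim_Cz$ for all $y,z\in\psi_H(V^1)$, and $\area\psi_H(V^1)\leq C\area V_H$. Let $Q^*(z)=\sup\{|Q(y)|:y\sim_Cz\}$. By the mean value inequality, there is a uniform $C'$ with
\[Q^*(z)\leq C'\delta(z)^{-2}\int_{y\sim_{C'}z}|Q(y)|.\]
Fubini's theorem then bounds $\int_AQ^*$ uniformly. As the disks $V_H$ are disjoint,
\[\int_{V^1}|\LL Q|\leq\sum\int_{\psi_H(V^1)}|Q|\leq C\sum\int_{V_H}Q^*\leq C\int_AQ^*.\]
So the differentials $\LL Q$ are holomorphic on $V^1$ and form a normal family there.

Suppose that the lemma is false. Then, along a sequence $n\to\infty$, there are coefficients $\nu_n=\nu/\|\nu\|_\infty$ and differentials $Q_n=\LL Q$ with $\int_V\nu_nQ_n\to1$. We may assume that $Q_n\to Q_\infty$ locally uniformly on $V^1$. Since $V\subset V^2\Subset V^1$, we have $Q_\infty\not\equiv0$. Also
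\[\int_O\big(|Q_n|-\Re(\nu_nQ_n)\big)\to0,\]
so $\nu_n\to\overline{Q_\infty}/|Q_\infty|$ in measure on $O$.

Now $\widetilde F\to G^r$. By Lemma~\ref{spread}, the limit $\overline{Q_\infty}/|Q_\infty|$ is invariant under $G^r:O'\to O$, where $O'=G^{-r}(O)$. Thus the meromorphic function $(G^r)^*Q_\infty/Q_\infty$ is positive almost everywhere on $O'$, and so it is constant. Let $z_0$ be the number of zeros of $Q_\infty$ in $O$, which is finite. The differential $(G^r)^*Q_\infty$ has $d^rz_0+2(d^r-1)$ zeros in $O'$, whereas $Q_\infty$ has at most $z_0$. This is a contradiction.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{close}]
Let $\Lambda_*=\inf_{k\in\HH}\Dil(k|_A)$, which is finite for each $n$. Apply Lemma~\ref{RS} to $k'|_A$ with $\kappa=\|\nu\|_\infty$, and extend the resulting map by $h$ outside $A$. By the gluing lemma we obtain an element of $\HH$. Lemmas~\ref{spread} and~\ref{gain} therefore give
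\[\Lambda_*\leq\frac{1+\vartheta}2(1+\eps_n)\Lambda_*+1.\]
Since $\eps_n\to0$, the number $\Lambda_*$ is uniformly bounded.

Choose $k\in\HH$ with $\Dil(k|_A)\leq2\Lambda_*$. Define a map equal to $\hat k$ on $V$, to $\tilde\psi_H\circ\hat k\circ\psi_H^{-1}$ on each maximal $V_H$ outside $V$, and to $h$ elsewhere. As for \eqref{plant}, it is a q.c.\ homeomorphism of $\cc$. By (a) and (b), its dilatation is at most $4\Lambda_*$. It equals $\bb$ on $\{\GG>\sup_V\GG\}$.

Before rescaling, $g(V)\subset V^0$ lies in a fixed bounded subset of the plane. Since $\GG\circ g=d^p\GG$, we get $\sup_V\GG\leq Cd^{-p}$ with a uniform $C$. Hence $c$ and $\tilde c$ are $\Lambda$-close for a uniform $\Lambda$, which is the required contradiction.
\end{proof}

\subsection{Promotion to a conformal conjugacy}\label{promotion}
We finish with the usual deformation argument; compare \cite{Ch}.

\begin{proof}[Proof of the rigidity theorem]
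Suppose that the continuum $X$ is not a point. Then $\partial X$ is infinite, and we choose $\Lambda$ distinct points in it. By Proposition~\ref{close}, some pair $c\neq\tilde c$ of them is $\Lambda$-close on infinitely many levels. A limit of the corresponding maps is a q.c.\ homeomorphism equal to $\bb$ on the basin of infinity. The basin is dense, so this map conjugates $P_c$ to $P_{\tilde c}$.

Let $\nu$ be its Beltrami coefficient. It is invariant and supported on the Julia set. For $|\lambda|\,\|\nu\|_\infty<1$, let $h_\lambda$ be the q.c.\ map with coefficient $\lambda\nu$ which fixes $0$ and is tangent to the identity at infinity. It conjugates $P_c$ to some $P_{c(\lambda)}$, where $c(\lambda)$ is holomorphic, $c(0)=c$ and $c(1)=\tilde c$. These conjugacies preserve external angles, so $c(\lambda)\in X$. As $c(\lambda)$ is not constant, $c$ is an interior point of $X$. This contradicts $c\in\partial X$.
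\end{proof}

\section{The satellite combinatorics}

By the rigidity theorem, a non-rigid infinitely renormalizable class has only finitely many primitive levels. On a satellite level with relative period $q$, the little Julia sets meet in groups of $q$ at a common point. The following observation shows that \textit{a priori} bounds restrict $q$.

\begin{lem}\label{petals}
Let $f$ be infinitely renormalizable, with a renormalization of modulus at least $\eps$. If $q$ of its little Julia sets have a common point, then $q\leq C(\eps,d)$.
\end{lem}

\begin{proof}
Around each $K_j$ the map $f^p$ has a polynomial-like restriction of modulus at least $\eps$. Its domain contains the $(\delta\diam K_j)$-neighborhood of $K_j$, where $\delta=\delta(\eps,d)>0$. It contains exactly one critical point $w_j$ of $f^p$, and $w_j\in K_j$. The points $w_j$ are distinct, because $0$ is not periodic.

Let $\Delta$ be the largest diameter among the $q$ sets. Each of them has diameter at least $\delta\Delta$, since otherwise it would lie in the domain around the largest one. So the $q$ points $w_j$ are $\delta^2\Delta$-separated and lie in a disk of radius $\Delta$.
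\end{proof}

\begin{proof}[Proof of the Corollary]
Let $P_c$ have \textit{a priori} bounds. If it has infinitely many primitive levels, then (i) and (ii) follow from the rigidity theorem. Otherwise Lemma~\ref{petals} shows that its relative periods are bounded, and so it satisfies $\mathcal{SL}$. Then (i) follows from \cite[Theorem 4.1]{Ch}, recalled in the Introduction. By \cite[Theorem A]{DL2}, every quadratic polynomial of bounded type has \textit{a priori} bounds. Together with (i), this shows that quadratic classes of bounded type are points, and proves (ii).

For (iii), by Yoccoz's theorems \cite{H} it is enough to consider infinitely renormalizable real parameters. A real satellite renormalization has relative period two. So either there are infinitely many primitive levels, or the type is bounded. In both cases the class is a point.
\end{proof}

Thus the local connectivity of the Mandelbrot set is reduced to the classes which are eventually satellite and have unbounded relative periods. In particular, any non-hyperbolic component of its interior must lie in such a class. For $d>2$, the eventually satellite classes of bounded type also remain, unless all their members are known to have \textit{a priori} bounds. The argument of \S 3 does not apply to satellite levels: there the little Julia sets touch, $W$ is infinite, and the periodic arcs excluded in Lemma~\ref{levy} do exist.

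\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{pseudo}]
Let $\Gamma$ be the union of the boundaries of the puzzle pieces of the same depth as $Y$, together with the exterior of the equipotential of that depth. The rays in $\Gamma$ land at preimages of repelling cycles, and the orbits of the landing points avoid $0$. So $\Gamma\cup\{0\}$ moves holomorphically near each parameter of $X$. By the $\lambda$-lemma and the connectedness of $X$, there is a q.c.\ map $h_0$ of $\cc$ which equals $\bb$ on $\Gamma$ (extended to the landing points) and sends $Y$ to $\widetilde Y$.

Define $h_{i+1}$ to be $h_0$ on $Y$. Outside $Y$, let it be the lift of $h_i$, through the coverings $f:\cc\setminus Y\to\cc\setminus f(Y)$ and $\tilde f:\cc\setminus\widetilde Y\to\cc\setminus\tilde f(\widetilde Y)$, which equals $\bb$ near infinity. Then $h_{i+1}=\bb$ on $\Gamma$, and $\Dil(h_{i+1})\leq\Dil(h_0)$ by the gluing lemma. The sequence $h_i$ stabilizes at every point of the basin of infinity, which is dense. So it converges to a q.c.\ map $h$ with the first three properties.

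Near an escaping point whose orbit avoids $Y$, the map $h$ is a lift of $\bb$, and hence conformal. The orbit of almost every point of the Julia set converges to the post-critical set \cite[Theorem 3.9]{Mc1}. This set lies in $\KK$, so such an orbit enters $Y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{restrict}]
All constants depend only on $\mu_0$ and $d$. Uniformize $\cc\setminus K$ by $\{\Im u>0\}/2\pi\mathbb Z$. By the Gr\"otzsch estimate, $B_0\setminus K$ contains the projection of a strip $0<\Im u<y_0$. By \eqref{pull}, the inverse of $g^n$ around $K$ lifts to a univalent map $\chi_n$ of this strip, which extends by reflection to $|\Im u|<y_0$. We may assume that $\chi_n=\chi_1^n$ on $\mathbb R$. Also, $\chi_n(u+2\pi d^n)=\chi_n(u)+2\pi$.

By Koebe's theorem the maps $\chi_n$ have uniformly bounded distortion on real intervals of length $2\pi d$. So there is $\lambda<1$ such that $|\chi_n(I)|\leq\lambda|\chi_n(I')|$ whenever $I\subset I'$ have lengths $2\pi$ and $2\pi d$. Since $|\chi_1(I')|=2\pi$, induction gives $|\chi_n(I)|\leq2\pi\lambda^n$. Hence there is a constant $r$ with $\chi_r'\leq1/2$ on $\mathbb R$.

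Put $\omega=\chi_1^{-1}$. Again by Koebe's theorem, $\omega,\dots,\omega^r$ are defined on a definite strip around $\mathbb R$, with bounded first and second derivatives. The function $v=\Im\sum_{n<r}\omega^n$ is $2\pi$-periodic. On a definite thinner strip it increases with $\Im u$ and is comparable to it. There, for $\Im u>0$,
\[v(\omega(u))-v(u)=\Im(\omega^r(u)-u)\geq\tfrac12\Im u\geq\kappa v(u)\]
for a constant $\kappa>0$. So for a small constant $s>0$, the set $K\cup\{v<s\}$ is a disk in $B_0$ whose pullback around $K$ lies in $K\cup\{v<s/(1+\kappa)\}$. This is the required restriction.
\end{proof}

\end{document}
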